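# The Riemann–Roch inequality for tropical surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Baker–Norine theorem to dimension two, in the form of a Riemann–Roch inequality. It holds on all compact tropical manifolds of dimension two and on Cartwright's tropical complexes with connected links, with no realizability assumption. The inequality conjectured by Cartwright is false, even on smooth tropical K3 surfaces. On tropical manifolds it becomes true after subtracting a topological invariant β, and the corrected bound is attained for every positive value of β.

## 1. Introduction

Let $A$ be a divisor on a tropical variety and $S$ a finite set of points. Say that $|A|$ *passes through* $S$ if some effective divisor linearly equivalent to $A$ has $S$ in its support. Following Cartwright [C2], let $h^0(A)$ be the least size of a set through which $|A|$ does not pass. On a curve, $h^0-1$ is the Baker–Norine rank, which satisfies the Riemann–Roch theorem [BN, GK, MZ].

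For a Cartier divisor $D$ on a tropical surface $X$ with canonical divisor $K$, put
$$RR(D)=\tfrac12 D\cdot(D-K)+\chi(X),$$
where $\chi(X)$ is the topological Euler characteristic. Cartwright proved the Hodge index theorem and Noether's formula for tropical surfaces [C1]. He then conjectured [C2, Conjecture 3.6] that
$$h^0(D)+h^0(K-D)\ \ge\ RR(D).\tag{1.1}$$
He allows only rational points in $S$. This can only increase $h^0$ and does not affect its vanishing, so our lower bounds and counterexamples hold under either convention.

**Previous results.** Sumi proved (1.1) for tropical abelian surfaces [S1] and smooth tropical toric surfaces [S2]. The specialization inequality of [C2] bounds $h^0$ from below when both $X$ and $D$ lift to an algebraic degeneration. Noether formulas for tropical manifolds appear in [Sh, LRS]. Tsutsui [T1, T2] interprets Riemann–Roch numbers as Euler characteristics in several cases, without bounding $h^0$. The recent cohomological approach of Karwa and Rabinoff [KR] concerns curves. To my knowledge, no Riemann–Roch lower bound was known for general tropical surfaces.

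**Setting.** A *surface* is one of the following.

* **(A)** A two-dimensional tropical complex that is locally connected through codimension 1, as in [C1], and whose canonical divisor is $\mathbb Q$-Cartier. More generally, we allow the polygonal surfaces of §2.
* **(B)** A compact connected tropical manifold of dimension two. Its local models are products of $\mathbb T^r=[-\infty,\infty)^r$ with the Bergman fan of any loopless matroid. Prescribed points are taken off the boundary at infinity.

In §2 we attach to each point a *defect* $\delta_x\in\mathbb Z_{\ge0}$, determined by the local intersection matrix. The sum $\delta(X)=\sum_x\delta_x$ is finite. It is zero in case (B), and for integral affine surfaces with focus–focus singularities. It is also zero for tropical complexes of projective semistable degenerations whose double curves are rational and whose components have irregularity zero.

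Call $x$ *regular* if $\delta_x=0$ and $x$ has a neighbourhood homeomorphic to $\mathbb R^2$. Interior points of facets are regular.

A *bubble* is a nonempty union $W$ of facets such that every edge of $W$ lies in at least two facets of $W$, and the map $H_1(W;\mathbb Q)\to H_1(X;\mathbb Q)$ is zero. This notion is unchanged by subdivision. Let $\beta(X)$ be the least size of a set of regular points meeting every bubble. It is at most the number of facets one must delete before $X$ collapses to a graph.

**Theorem 1 (Riemann–Roch).** *For every Cartier divisor $D$ on a surface $X$,*
$$h^0(D)+h^0(K-D)\ \ge\ RR(D)-\beta(X)-\delta(X).$$

The term $\beta$ disappears when the prescribed points meet the bubbles.

**Theorem 2.** *Let $P,Q\subset X$ be finite sets with $|P\cup Q|<RR(D)-\delta(X)$. Assume:*

**(H)** *Every bubble contains a regular point lying in exactly one of $P$ and $Q$; or $X$ is a closed topological 2-manifold and $P=Q=\emptyset$.*

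*Then $|D|$ passes through $P$, or $|K-D|$ passes through $Q$.*

**Corollary 3.** *Inequality (1.1) holds if $\delta(X)=0$ and $X$ either has no bubble or is a closed topological 2-manifold.*

This contains both of Sumi's inequalities. It also covers all products of two tropical curves, all tropical manifolds that collapse to a graph, and all closed integral affine surfaces with focus–focus singularities, including affine K3 and Enriques surfaces.

**Corollary 4.** *On any surface, if $D^2>0$ then $\max\{h^0(mD),h^0(-mD)\}\ge \frac12m^2D^2-O(m)$.*

**Theorem 5.** *Cartwright's conjecture is false.*

1. *It fails on a simplicial tropical surface with eight triangles, $K\sim0$ and $\delta=0$.*
2. *For every $b\ge1$ there are a compact tropical manifold $X$ with $\beta(X)=b$ and a Cartier divisor $D$ with $RR(D)=b$ and $h^0(D)=h^0(K-D)=0$. For $b=1$ it is a smooth tropical K3 surface.*

Thus the term $\beta$ in Theorem 1 is sharp. I do not know whether the term $\delta$ is ever needed.

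**Method.** We write $RR(D)$ as a sum of local indices of a generic function (§3), in the spirit of Banchoff [Ba] and Tsutsui [T1]. Apart from defects, positive indices occur only at generalized minima and maxima. If $|D|$ does not pass through $P$, some function has no minima outside $P$. If $|K-D|$ does not pass through $Q$, another has no maxima outside $Q$. The central step (§4) finds one function with both properties, unless a bubble obstructs it. Sections 5 and 6 pass from this discrete statement to actual divisors.

## 2. Local theory

### 2.1. Polygonal surfaces

Consider a finite connected regular cell complex of pure dimension two. Each facet is a compact convex polygon in $\mathbb R^2$ with sides of rational slope. Vertices may be irrational, and angles may equal $\pi$. Gluings preserve lattice length.

Let $e$ be an edge with primitive direction $u$, lying in $d=\deg e$ facets. In each facet choose an inward vector $u_i$ such that $(u,u_i)$ is a lattice basis. We require $e$ to carry a formal relation
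$$u_1+\dots+u_d=\alpha u,\qquad \alpha\in\mathbb Z,\tag{2.1}$$
which changes in the evident way with the choices.

A *PL function* $\psi$ is continuous and has finitely many affine pieces, each with integer gradient. Inside facets, $\operatorname{div}\psi$ is the weighted corner locus, with convex corners positive. Along $e$ its multiplicity is $\sum_i\partial_{u_i}\psi-\alpha\,\partial_u\psi$. The canonical divisor is $K=\sum_e(\deg e-2)[e]$. The complexes in (A) are of this form, after a barycentric subdivision if they are not regular.

A *fan at $x$* is a subdivision of the tangent cone into unimodular cones. Its *link* is the graph formed by its rays and two-dimensional cones. We order vectors indexed by the rays coordinatewise. We write $\mathbf 1_e$ for the basis vectors and $\mathbf 1$ for their sum.

We recall three facts from [C1, §2].

* The conewise linear function with slope vector $n$ has divisor $Mn$. Here $M=M_x$ is the adjacency matrix of the link, with diagonal entries $-\alpha$ given by (2.1). For a ray inside a facet, one uses the relation that holds in the plane.
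* Write $A_x$ for the coefficient vector of a divisor $A$ supported on the rays. If $D$ is Cartier, then $D_x=M_xf_x$ with $f_x$ integral, and $D\cdot A=\sum_x f_x\cdot A_x$.
* Two fans have a common refinement obtained from each by *blow-ups*. A blow-up inserts the sum of the two generators of a cone. It adds one negative square to the form $M$.

Put $k=K_x$, so $k_e=\deg e-2$. The complex is a *polygonal surface* if at every point the link is connected, $M$ has exactly one positive eigenvalue, and $k$ lies in the rational image of $M$. These conditions do not depend on the fan.

By Perron–Frobenius there is a vector $g$ with positive entries such that $Mg=\lambda g$ and $\lambda>0$. Hence
$$n\le\sigma\quad\Longrightarrow\quad g\cdot Mn\le g\cdot M\sigma.\tag{2.2}$$

### 2.2. The defect

Put $c=k-M\mathbf 1$, so $c_e=-2-M_{ee}$. For an integer vector $E$ define the integer
$$\chi_x(E)=1+\tfrac12E\cdot(ME-c).$$
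Call $E$ *nef* if $ME\ge0$ and *conef* if $ME\le c$. Since $c$ lies in the image of $M$,
$$ME=0\ \text{ or }\ ME=c\quad\Longrightarrow\quad\chi_x(E)=1.\tag{2.3}$$
Direct calculation gives
$$\chi_x(E-\mathbf 1_e)-\chi_x(E)=-(ME)_e-1,\qquad \chi_x(E+\mathbf 1_e)-\chi_x(E)=(ME-c)_e-1.\tag{2.4}$$

**Definition 2.1.** A *$d$-splitting* is a partition $\{E:\chi_x(E)>d\}=U^+\sqcup U^-$ such that:

* **(S1)** $U^+$ has no infinite strictly decreasing sequence, and $U^-$ has no infinite strictly increasing sequence.
* **(S2)** There are no $E\in U^+$, $E'\in U^-$ and ray $e$ with $E\le E'+\mathbf 1_e$.

The *defect* $\delta_x$ is the least integer $d\ge0$ for which a $d$-splitting exists.

By (S2), two vectors of $U^+\cup U^-$ that differ by some $\mathbf 1_e$ lie in the same part. The use of level sets of $\chi_x$, and the descent in part (c) below, are modelled on constructions in singularity theory [La, Ne].

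**Lemma 2.2.**

(a) *The defect is finite and independent of the fan.*

(b) *In any splitting, $\chi_x$ is unbounded above on both parts.*

(c) *For $E\in U^+$ there is a nef $F\in U^+$ with $F\le E$ and $\chi_x(F)\ge\chi_x(E)$. For $E\in U^-$ there is a conef $F\in U^-$ with $F\ge E$ and $\chi_x(F)\ge\chi_x(E)$.*

*Proof.* (a) The form $M$ is negative semidefinite on $g^\perp$, and $c\perp\ker M$. So $\chi_x$ has an integer upper bound $d\ge0$ on the slab $|g\cdot E|\le\max_e g_e$. The sign of $g\cdot E$ then defines a $d$-splitting.

Now blow up the cone between $e_1$ and $e_2$, creating a ray $e_0$. Let $E^*$ extend $E$ by the value $E_{e_1}+E_{e_2}$ on $e_0$. The new function satisfies
$$\chi_x'(E^*+j\mathbf 1_{e_0})=\chi_x(E)-\tfrac12j(j-1).$$
Given a $d$-splitting for the old fan, assign $E^*+j\mathbf 1_{e_0}$ to the part of $E$. Property (S2) is inherited. So is (S1), because only finitely many $j$ occur for each $E$.

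Conversely, given a $d$-splitting for the new fan, assign $E$ to the common part of $E^*$ and $E^*+\mathbf 1_{e_0}$. Then (S1) is clear. Property (S2) holds because $E\le E'+\mathbf 1_e$ implies $E^*\le (E'^*+\mathbf 1_{e_0})+\mathbf 1_e$.

(b) Choose a positive integer vector $G$ with $G\cdot MG>0$. Then $\chi_x(\pm nG)\to\infty$. By (S1), $\pm nG\in U^\pm$ for all large $n$.

(c) If $E\in U^+$ and $(ME)_e<0$, replace $E$ by $E-\mathbf 1_e$. By (2.4), $\chi_x$ does not decrease, so we stay in $U^+$. By (S1) the process stops, at a nef vector. The other case is symmetric. ∎

**Lemma 2.3.** *We have $\delta_x=0$ in each of the following cases.*

(a) *$M$ is the intersection matrix of smooth rational curves $C_e$ on a smooth projective surface $Y$ with $H^1(Y,\mathcal O_Y)=0$.*

(b) *The tangent cone is the Bergman fan of a loopless matroid of rank three.*

*Proof.* (a) Identify $E$ with $\sum E_eC_e$. Adjunction gives $K_Y\cdot C_e=c_e$, so $\chi(\mathcal O_Y(E))=\chi_x(E)+p_g$. When $\chi_x(E)>0$, put $E$ in $U^+$ if $H^0(Y,E)\neq0$, and in $U^-$ otherwise. In the second case $h^0(Y,K_Y-E)>p_g$. Intersecting with an ample class proves (S1).

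A violation of (S2) would give
$$h^0(Y,K_Y+C_e)\ge h^0(Y,K_Y-E')>p_g.$$
This contradicts the adjunction sequence, since $C_e$ is rational.

(b) We may assume that the matroid is simple. Take the fine subdivision, whose rays are the elements $i$ and the rank-two flats $F$. Let $H$ and the $Z_F$ be orthogonal vectors with $H^2=1$ and $Z_F^2=-1$. By the computation in [C1, §5], $M$ is the Gram matrix of
$$C_i=H-\sum_{F\ni i}Z_F,\qquad C_F=Z_F.$$
The vector $c$ is given by pairing with $-3H+\sum Z_F$. In particular, the axioms of a polygonal surface hold at $x$.

Write $\sum E_eC_e=dH-\sum m_FZ_F$, so that $d=\sum_iE_i$. Then
$$\chi_x(E)=\tfrac12(d+1)(d+2)-\tfrac12\sum_Fm_F(m_F+1).$$
Thus $\chi_x(E)>0$ forces $d\ge0$ or $d\le-3$. Let these conditions define $U^+$ and $U^-$. Property (S2) is immediate. Property (S1) holds because $d$ is monotone in $E$, and each value of $d$ allows only finitely many $E$. ∎

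Part (a) applies at every point that is not a vertex. Take two horizontal and $d$ vertical rulings in $\mathbb P^1\times\mathbb P^1$, where $d$ is the degree of the edge through $x$, or $d=2$ inside a facet. Hence $\delta(X)$ is finite. For a focus–focus point, take $d=2$ and blow up general points on one of the four curves. For a vertex of a degeneration as in §1, take the corresponding component with its double curves.

## 3. An index formula

Let $\Delta$ be a polygonal surface whose facets are unimodular triangles. At each vertex use the fan given by the edges. By (2.1), the diagonal entries belonging to the two ends of an edge $e$ sum to $-\deg e$.

For a real 1-cochain $\gamma$, let $\gamma_x$ be its vector of values on the edges leaving $x$. If $\gamma$ is a cocycle, the preceding identity shows that
$$(M_x\gamma_x)_e\ \text{ has the same value at both ends $x$ of }e.\tag{3.1}$$

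**Proposition 3.1.** *Let $D$ be a Cartier divisor supported on edges, with $D_x=M_xf_x$ and $f_x$ integral. Let $\gamma$ be a real cocycle that is not an integer on any edge. Then*
$$\sum_x\chi_x\big(\lfloor f_x+\gamma_x\rfloor\big)=RR(D).$$

*Proof.* The rule $u=\lfloor\gamma\rfloor+\frac12$ changes sign with the orientation, so it defines a cochain. The fractional parts of $\gamma$ around a triangle sum to 1 or 2. Hence $du=\pm\frac12$ on every triangle.

Put $w=f_x+u_x$. Then $\lfloor f_x+\gamma_x\rfloor=w-\frac12\mathbf 1$, and
$$\chi_x(w-\tfrac12\mathbf 1)=1+\tfrac12w\cdot Mw-\tfrac12k\cdot w-\tfrac18\mathbf 1\cdot M\mathbf 1+\tfrac14k\cdot\mathbf 1.$$
Sum over $x$, writing $\nu_i$ for the number of $i$-cells. The sums of $u_x\cdot M_xf_x$ and of $k\cdot u_x$ vanish, because the two ends of each edge cancel. Grouping the other terms by triangles gives
$$\sum_xu_x\cdot M_xu_x=-\sum_{\text{triangles}}(du)^2=-\frac{\nu_2}4,$$
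$$\sum_x\mathbf 1\cdot M_x\mathbf 1=3\nu_2,\qquad \sum_xk\cdot\mathbf 1=6\nu_2-4\nu_1.$$
The total is $\frac12(D^2-D\cdot K)+\nu_0-\nu_1+\nu_2$. ∎

## 4. The discrete theorem

Keep $\Delta$ and $D$ as in §3. Let $\Delta_N$ be the standard subdivision of each facet into $N^2$ triangles, rescaled to be unimodular. Its vertices are *old vertices*, *edge vertices* or *inner vertices*, according to the dimension of the open cell of $\Delta$ containing them.

Let $A$ be an integer combination of edges of $\Delta$, and let $S$ be a set of old vertices. A *weak section of $A$ through $S$* is a real function $\varphi$ on the vertices of $\Delta_N$ such that at each vertex $x$ some integer vector $n_x$ satisfies
$$n_x\le(d\varphi)_x,\qquad A_x+M_xn_x\ge0,\qquad A_x+M_xn_x\ne0\ \text{ if }x\in S.$$

**Proposition 4.1.** *Let $P,Q$ be sets of old vertices satisfying the hypotheses of Theorem 2. For every $N\ge5$, either $D$ has a weak section through $P$, or $K-D$ has a weak section through $Q$.*

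*Proof.* Suppose that neither exists.

**Step 1. Two monotone operators.** At each vertex $x$ of $\Delta_N$ choose a $\delta_x$-splitting $U_x^\pm$, and an integral $f_x$ with $M_xf_x=D_x$. Put $V_x^+=U_x^+$ if $x\notin P$, and
$$V_x^+=\{E\in U_x^+:\chi_x(E)>\delta_x+1\}\quad\text{if }x\in P.$$
Define $V_x^-$ in the same way from $U^-_x$ and $Q$. These sets are nonempty, and Lemma 2.2(c) holds for them.

Fix a real cocycle $\eta$, for now zero. For a vertex function $\varphi$ put $s_x=f_x+(d\varphi+\eta)_x$, and define
$$a_x(\varphi)=\varphi(x)+\max_{E\in V_x^+}\ \min_e\,(s_x-E)_e,$$
$$b_x(\varphi)=\varphi(x)+\min_{E\in V_x^-}\ \max_e\,(s_x-E-\mathbf 1)_e.$$
For $E\in V_x^+$ and $E'\in V_x^-$, (S2) gives a ray with $E_e\ge E'_e+1$. Hence both quantities are finite and $a_x\le b_x$. The extrema are attained, since the possible values form a discrete set.

Both $a_x$ and $b_x$ are nondecreasing functions of the values of $\varphi$ at the neighbours of $x$, and they do not depend on $\varphi(x)$. They commute with adding constants. So they are 1-Lipschitz for the supremum norm. By Lemma 2.2(c),
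$$\begin{aligned}\varphi(x)\le a_x(\varphi)&\iff E\le s_x\ \text{ for some nef }E\in V_x^+,\\ \varphi(x)\ge b_x(\varphi)&\iff s_x\le E+\mathbf 1\ \text{ for some conef }E\in V_x^-.\end{aligned}\tag{4.1}$$

Suppose $\varphi\le a(\varphi)$ at all vertices. Then $n_x=E-f_x$ exhibits $\varphi$ as a weak section of $D$ through $P$. The nonvanishing at $P$ follows from (2.3).

Suppose instead that $\varphi\ge b(\varphi)$ at all vertices. Then $n_x=f_x-E-\mathbf 1$ satisfies $n_x\le-(d\varphi)_x$ and $(K-D)_x+Mn_x=c-ME$. So $-\varphi$ is a weak section of $K-D$ through $Q$. Both possibilities are excluded by assumption.

**Step 2. Strict barriers.** We first record a Harnack principle. Suppose a function on a finite connected graph satisfies $g_x\cdot(d\varphi)_x\ge-C$ at each vertex, for fixed positive weight vectors $g_x$. Then its oscillation is bounded in terms of $C$. Indeed, if $\varphi(x)$ is within a bounded distance of $\max\varphi$, so are the values at all neighbours of $x$.

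We now use the discount method of nonlinear Perron–Frobenius theory (compare [GG]). For $0<t<1$, the contraction $t\,a$ has a fixed point $\varphi_t$. The vector
$$a(\varphi_t)-\varphi_t=(t^{-1}-1)\varphi_t$$
has norm at most $C=\|a(0)\|$. So at each vertex $s_x+C\mathbf 1$ dominates a nef vector. By (2.2) and the Harnack principle, the oscillation of $\varphi_t$ is bounded. Subtracting constants and letting $t\to1$ along a subsequence, we obtain $\varphi^+$ and a real number $\mu$ with $a(\varphi^+)=\varphi^++\mu$. Step 1 forces $\mu<0$.

The same argument applies to $b$, since $g\cdot E$ is bounded above on conef vectors. After adding a constant we have functions $\varphi^-\le\varphi^+$ with
$$a_x(\varphi^+)<\varphi^+(x),\qquad \varphi^-(x)<b_x(\varphi^-)\qquad\text{for all }x.\tag{4.2}$$

These strict inequalities persist for small $\eta$. If $H_1(\Delta;\mathbb Q)=0$, keep $\eta=0$. Otherwise choose a small generic $\eta$, whose period is nonintegral on every integral cycle that is nonzero in $H_1(\Delta;\mathbb Q)$.

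**Step 3. A function between the barriers.** For a given $\varphi$, call $x$ *strict* if $a_x<\varphi(x)<b_x$, and *degenerate* if $a_x=\varphi(x)=b_x$. Call $\varphi$ *good* if every vertex is strict or degenerate.

By Brouwer's theorem, the map
$$\varphi\longmapsto\max\big\{\varphi^-,\ \min\{\varphi^+,\tfrac12(a(\varphi)+b(\varphi))\}\big\}$$
has a fixed point in $[\varphi^-,\varphi^+]$. This fixed point is good. That is clear at vertices where $\varphi(x)=\frac12(a_x+b_x)$. If $\varphi(x)=\varphi^+(x)<\frac12(a_x+b_x)$, then $a_x(\varphi)\le a_x(\varphi^+)<\varphi(x)$ by (4.2), so $x$ is strict. The remaining case is symmetric.

A *tie* is an edge on which $d\varphi+\eta$ is an integer. A *cluster* is a connected component of the graph formed by all vertices and the ties. Choose a good $\varphi$ with as few ties as possible. We claim that *each cluster contains at most one strict vertex.*

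To see this, change the values at the strict vertices by distinct amounts of size at most $\varepsilon$. Then solve $\varphi'(x)=\frac12(a_x(\varphi')+b_x(\varphi'))$ at the formerly degenerate vertices, with $\|\varphi'-\varphi\|\le\varepsilon$. This is possible by Brouwer's theorem and the 1-Lipschitz property.

For small $\varepsilon$, strict vertices stay strict and no new tie appears. So $\varphi'$ is good, and by minimality every tie persists. Hence $\varphi'-\varphi$ is constant on each cluster. This proves the claim.

**Step 4. A degenerate vertex exists.** Suppose all vertices are strict. Then the clusters are single vertices, so there are no ties. Strictness implies $\lfloor s_x\rfloor\notin V_x^+\cup V_x^-$. Hence $\chi_x(\lfloor s_x\rfloor)$ is at most $\delta_x$ outside $P\cup Q$, and at most $\delta_x+1$ on $P\cup Q$. Proposition 3.1 gives
$$RR(D)\le\delta(\Delta)+|P\cup Q|,$$
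contrary to hypothesis.

**Step 5. Degenerate vertices have many ties.** Let $x$ be degenerate. By (4.1) there are a nef $E\in V_x^+$ and a conef $E'\in V_x^-$ with $E\le s_x\le E'+\mathbf 1$. The integer vector $G=E'+\mathbf 1-E$ satisfies
$$G\ge0,\qquad MG\le c+M\mathbf 1=k.$$
It has a zero entry by (S2). If $G_e=0$, then $e$ is a tie. Moreover, the sum of $G$ over the neighbours of $e$ in the link, counted with multiplicity, is at most $\deg e-2$. So at least two of those neighbours also have $G=0$. We conclude:

(i) The ties at $x$ contain the rays of a cycle in the link.

If the link is itself a cycle, then $G=0$ and $k=0$. It follows that $ME=0$ and $ME'=c$. With (2.3) this gives:

(ii) If the link of $x$ is a cycle, then $s_x$ is integral, $Ms_x=0$, and $x\notin P\cup Q$.

**Step 6. The ties form a bubble.** Let $Y$ be a cluster containing a degenerate vertex. Let $y$ be its strict vertex, if it has one. Every other vertex of $Y$ is degenerate.

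The link of an inner vertex is a hexagon. The link of an edge vertex is a union of paths of length three with common ends, one for each adjacent facet of $\Delta$. So (i) has three consequences:

* A degenerate inner vertex is tied to all six neighbours.
* A degenerate edge vertex is tied to all four of its neighbours in each of at least two facets.
* A degenerate old vertex is tied to at least two edge vertices.

An edge vertex has an inner neighbour in each adjacent facet. Hence $Y$ contains a degenerate inner vertex. Let $W$ be the union of the facets of $\Delta$ that contain a degenerate inner vertex of $Y$. The inner vertices of a facet span a 2-connected graph, so all inner vertices of $W$ lie in $Y$.

Let $e$ be a side of a facet of $W$. Since $N\ge5$, there is an edge vertex $x\neq y$ on $e$ that is not adjacent to an endpoint of $e$. It has two inner neighbours in each facet containing $e$. In the given facet one of them is degenerate, so $x$ lies in $Y$ and is degenerate. Therefore $e$ lies in at least two facets of $W$.

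If $y$ is not interior to $e$, the ties propagate from $x$ along all of $e$. If $y$ is interior to $e$, the other two sides of the facet consist of ties. Thus every integral cycle in $W$ is homologous to a cycle of ties, on which $\eta$ has integer period. By the choice of $\eta$, $W$ is a bubble.

**Step 7. Contradiction with (H).** Suppose $W$ contains a regular point $p$ lying in exactly one of $P,Q$. Some edge of $W$ at $p$ consists of ties, so $p\in Y$. By (ii), $p$ is not degenerate, so $p=y$.

The link of $p$ is a cycle, so all facets at $p$ lie in $W$. By Step 6, all edges at $p$ are ties. The neighbours of $p$ are therefore degenerate, and their links are cycles. By (ii) and (3.1), $s_p$ is integral and $Ms_p=0$. Thus $\chi_p(s_p)=\chi_p(s_p-\mathbf 1)=1>\delta_p$.

Here $k=0$. By Lemma 2.2(c) and (2.2), we have $g\cdot E\ge0$ on $U_p^+$ and $g\cdot(E+\mathbf 1)\le0$ on $U_p^-$. Since $g\cdot s_p=0$, it follows that $s_p\in U_p^+$ and $s_p-\mathbf 1\in U_p^-$. If $p\notin P$, this gives $\varphi(p)\le a_p$. If $p\notin Q$, it gives $\varphi(p)\ge b_p$. Either conclusion contradicts the strictness of $p$.

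Finally, suppose $\Delta$ is a closed manifold and $P=Q=\emptyset$. Then $W=\Delta$, so $H_1(\Delta;\mathbb Q)=0$ and $\eta=0$. The graph of $\Delta_N$ stays connected when $y$ is deleted. By (ii), every vertex other than $y$ is degenerate. By (ii) and (3.1), every $s_x$ is integral with $Ms_x=0$. So $\varphi$ is a weak section of $D$, again a contradiction. ∎

## 5. From weak sections to effective divisors

A weak section need not give a PL function with integer slopes. We obtain one by letting $N\to\infty$. The next proof uses the viscosity test for convexity (compare [ALL]).

**Lemma 5.1.** *Let $\psi$ be a Lipschitz function on a convex open subset of $\mathbb R^2$. Suppose its restriction to each horizontal and each vertical line is convex and piecewise linear with integer slopes. Then $\psi$ is a maximum of finitely many affine functions with integer gradients.*

*Proof.* Suppose a smooth function $h$ touches $\psi$ from above at a point, which we take to be the origin. Then $\psi$ is differentiable there along both axes, so $\nabla h(0)$ is integral. Subtract the tangent plane of $h$. Near the origin we then have $\psi(z)\le C|z|^2$, and $\psi\ge0$ on the axes. Also
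$$\psi(x,y)\ge2\psi(0,y)-\psi(-x,y)\ge-C(x^2+y^2).$$
By separate convexity, horizontal and vertical slopes within distance $r$ of the origin are $O(r)$. Being integers, they vanish for small $r$. So $\psi$ is affine near every point where it is touched from above.

Suppose $\psi$ is not convex. Choose affine coordinates $(s,t)$ and subtract an affine function so that $\psi(\pm1,0)=0$ and $\psi(0,0)=3\varepsilon>0$. On a thin rectangle around this segment, $\psi+\varepsilon s^2-Rt^2$ has an interior maximum when $R$ is large. There $\psi$ is touched from above, so it is affine nearby. The term $\varepsilon s^2$ then rules out a maximum.

Thus $\psi$ is convex. Its gradient takes finitely many values, all integral, and the lemma follows. ∎

**Proposition 5.2.** *If $A$ has a weak section through $S$ on $\Delta_N$ for infinitely many $N$, then $|A|$ passes through $S$.*

*Proof.* Let $\psi_N$ be the function on $\Delta$ obtained by interpolating $\varphi_N/N$ linearly on the small triangles. Its outgoing slopes at a vertex $x$ are $\sigma=(d\varphi_N)_x$. We derive three inequalities.

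*Along grid lines.* Let $e,e'$ be opposite rays along a grid line, at a vertex that is not old. Let $e_1,e_2$ be the two rays between them in one facet. Since $A$ vanishes on $e_1$ and $e_2$,
$$n_e+n_{e'}=(Mn)_{e_1}+(Mn)_{e_2}\ge0,\qquad\text{so}\qquad-\sigma_{e'}\le n_e\le\sigma_e.\tag{5.1}$$
Thus $\psi_N$ is convex on every grid line, including the edges of $\Delta$. Moreover, an integer lies weakly between any two consecutive slopes.

*At edge vertices.* Let the edge $vw$ have opposite vertices $z_i$ and relation $\sum(z_i-v)=\alpha(w-v)$. Put $\bar u=v-w$ if $\alpha>0$, and $\bar u=w-v$ otherwise. The inequality $A+Mn\ge0$ on the ray $w-v$, together with (5.1), gives
$$\sum_i\sigma_{z_i-v}+|\alpha|\,\sigma_{\bar u}\ge-A_{vw}.\tag{5.2}$$

*At old vertices.* By (2.2),
$$g\cdot(A_v+M\sigma)\ge0,\qquad\text{and}\qquad g\cdot(A_v+M\sigma)\ge\min_eg_e\ \text{ if }v\in S.\tag{5.3}$$

Next we bound the slopes independently of $N$. By convexity, the slope at $v$ along an edge $vw$ is at most $\psi_N(w)-\psi_N(v)$. So (5.3) and the Harnack principle bound the oscillation of $\psi_N$ on the old vertices. Normalize these values to be bounded. The slopes at old vertices are then bounded above, and hence below by (5.3). By convexity, all slopes along edges of $\Delta$ are bounded, and $\psi_N$ is bounded above everywhere.

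Consider a small triangle with base $[x,x']$ on an edge of $\Delta$ and apex $x''$. One of the grid lines from $x$ and $x'$ through $x''$ has length at least $\frac12$. Its initial slope is therefore bounded above. The initial slope of the other differs from it by the slope on $[x,x']$, so it is also bounded above. Now (5.2), and its counterpart with $v,w$ exchanged, bound these initial slopes below. By (5.1), all slopes are bounded.

A subsequence of the $\psi_N$ thus converges uniformly to a Lipschitz function $\psi$. By (5.1), each grid line has a bounded number of steps with nonintegral slope. So on every line parallel to a side of a facet, $\psi$ is convex and piecewise linear with integer slopes. By Lemma 5.1, $\psi$ is PL and convex on each facet.

Inequalities (5.2) and (5.3) are nondecreasing in each slope. By convexity they remain true when slopes are replaced by difference quotients over a fixed small distance. They therefore pass to the limit, and hold for the directional derivatives of $\psi$.

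At a general point of an edge, (5.2) says that $A+\operatorname{div}\psi$ has nonnegative multiplicity. So this divisor is effective. If its support missed some $v\in S$, then $\psi$ would be conewise linear at $v$ with $A_v+M\sigma=0$, contrary to (5.3). ∎

Propositions 4.1 and 5.2 prove Theorem 2 when $X$ is unimodularly triangulated, $D$ is supported on edges, and $P\cup Q$ consists of vertices.

## 6. Completion of the proofs

### 6.1. Arbitrary edge lengths

**Lemma 6.1.** *Let $X$ be a polygonal surface, $A$ an integer combination of edges, and $S$ a set of vertices. Let $X_j$ have the same cells, directions and relations as $X$, with edge lengths converging to those of $X$. Suppose $A+\operatorname{div}\psi_j$ is effective on $X_j$ and contains $S$. Then the slopes of the $\psi_j$ are uniformly bounded. After adding constants, a subsequence converges to a PL function $\psi$ on $X$ such that $A+\operatorname{div}\psi$ is effective and contains $S$.*

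*Proof.* At each vertex $v$ fix a fan having a ray inside every adjacent facet. Let $\sigma$ be the slopes of $\psi_j$ on its rays. The conewise linear function with these slopes dominates the germ of $\psi_j-\psi_j(v)$ and agrees with it on the rays. Hence $A_v+M\sigma\ge0$, and $g\cdot\sigma$ is bounded below.

Normalize $\max\psi_j=0$. By convexity on facets, the maximum is attained at a vertex. Suppose $\psi_j(v)$ is bounded. Then the entries of $\sigma$ are bounded above by convexity, and hence also below. So $\psi_j$ is bounded at a point of each adjacent facet that stays away from that facet's boundary. A nonpositive convex function bounded at such a point is bounded on the whole facet. By connectedness, the $\psi_j$ are uniformly bounded, and so are their slopes along edges.

On each edge choose the $u_i$ so that $\alpha=0$. At a general point of the edge, convexity toward an interior point of the facet bounds each $\partial_{u_i}\psi_j$ above. Effectivity bounds their sum below, so each is bounded. Convexity along horizontal and vertical lines now bounds all slopes.

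On each facet, $\psi_j$ is thus a maximum of affine functions with gradients in a fixed finite set. Pass to a subsequence along which the gradients that occur are fixed and the constant terms converge. This defines $\psi$. For $z$ interior to an edge $e$ and small $\varepsilon$, the inequality
$$\sum_i\big(\psi_j(z+\varepsilon u_i)-\psi_j(z)\big)\ge-\varepsilon A_e$$
passes to the limit. So $A+\operatorname{div}\psi$ is effective.

We may also assume that at $v\in S$ all the $\psi_j-\psi_j(v)$ have the same germ $\theta$. By convexity, the germ $\theta'$ of $\psi-\psi(v)$ satisfies $\theta'\ge\theta$. On a fan where both are conewise linear, (2.2) gives
$$g\cdot(A_v+M\theta')\ge g\cdot(A_v+M\theta)>0.$$
So $v$ lies in the support. ∎

*Proof of Theorem 2 for polygonal surfaces.* Subdivide $X$ so that $D$ is supported on edges and $P\cup Q$ consists of vertices. The conditions that the facets close up are homogeneous linear equations in the edge lengths, with integer coefficients. So $X$ is a limit of surfaces $X_j$ with rational edge lengths.

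The local equations of $D$, the number $RR(D)$, the defects and the bubbles are the same on $X_j$ as on $X$. After rescaling, the facets of $X_j$ are lattice polygons. Triangulating them using all lattice points gives a unimodular triangulation. So Theorem 2 holds on each $X_j$. One of its two conclusions holds for infinitely many $j$, and Lemma 6.1 transfers it to $X$. ∎

### 6.2. The boundary at infinity

Let $X$ be of type (B). Near its boundary $\partial X$, it has charts $\mathbb T^2$ at corners and $\Sigma_d\times\mathbb T$ elsewhere. Here $\Sigma_d$ is a tropical line with $d\ge2$ rays. Write $y$ for the coordinate on $\mathbb T$. A change of chart adds to $y$ a function on $\Sigma_d$, so vertical rays are well defined.

A PL function has finitely many pieces on $X\setminus\partial X$. Its order along $\partial X$ is its eventual slope in $y$. The coefficient of $K$ along $\partial X$ is $-1$. Every Cartier divisor class has a representative with real-valued local equations [JRS, §4], and we take $D$ of this form. Near $\partial X$ these equations are independent of $y$, and they are constant near corners. So there $D$ consists of vertical rays.

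*Proof of Theorem 2 in case (B).* We first truncate $X$. Cut $\partial X$ at finitely many noncorner points into closed arcs, each lying in a chart. Include the branch points and the ends of $D$ among the cut points. Choose a point far out on the vertical ray over each cut point.

Over an arc without a corner, join the two chosen points by the graph of a PL function with integer slopes. Over an arc with a corner, join them by two segments parallel to the axes. Push this graph outward by $R$ and remove the part beyond it. This gives an exhaustion of $X\setminus\partial X$ by compact deformation retracts $X_R$ of $X$, each containing $P\cup Q$ in its interior. If $\partial X$ is empty, take $X_R=X$.

Cover $X_R$ by finitely many small polygons with rational slopes, and cut the resulting regions into convex pieces. Give each new boundary edge the relation (2.1) with $u_1$ vertical and $\alpha=0$.

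At a new boundary point, $M$ is the intersection matrix of a section and $d$ fibres on a Hirzebruch surface. At a corner it is that of two meeting rulings of $\mathbb P^1\times\mathbb P^1$. These matrices have one positive eigenvalue, and $k$ lies in their image. By Lemma 2.3, $X_R$ is a polygonal surface of defect zero.

The restriction of $D$ is Cartier. The new boundary contributes to $D\cdot K$ exactly as $\partial X$ did, and contributes nothing to $D^2$. So $RR(D)$ is unchanged. Every bubble of $X_R$ is a bubble of $X$. Theorem 2 therefore applies to $X_R$.

For one fixed choice $(A,S)\in\{(D,P),(K-D,Q)\}$ we thus obtain solutions $\psi_R$ for arbitrarily large $R$. By convexity on vertical rays, $\psi_R$ restricts to a solution on $X_{R'}$ for $R'<R$. Lemma 6.1 and a diagonal argument give a locally PL limit $\psi$ on $X\setminus\partial X$. The divisor $A+\operatorname{div}\psi$ is effective there and contains $S$.

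It remains to check finiteness and effectivity at $\partial X$. In a boundary chart, add a local equation of $A$ to $\psi$. Then $\psi$ is convex on each piece of the chart, and $\partial_y\psi\ge0$.

Near a noncorner point, consider the closed half-strips over a small star in $\Sigma_d$. The vertical slopes are bounded integers. A continuous convex function on a closed half-strip has the same asymptotic slope on all vertical rays. Call this slope $a\ge0$.

On each vertical ray, $\psi-ay$ decreases to a constant value as $y\to-\infty$. These values form a finite convex function on each arm of the star, so $\psi-ay$ is bounded. Hence the outgoing horizontal slopes are bounded above on a smaller star. Their sum at the centre is nonnegative, so they are also bounded below.

Near a corner, both partial derivatives are nonnegative. They are bounded above by their values along the two rays bounding a quadrant, and those rays end at noncorner points.

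So $\psi$ has finitely many pieces, and $A+\operatorname{div}\psi$ is effective along $\partial X$. ∎

### 6.3. Consequences

*Proof of Theorem 1.* Choose $P$ and $Q$ of sizes $h^0(D)$ and $h^0(K-D)$ through which $|D|$ and $|K-D|$, respectively, do not pass. Choose a set $S$ of $\beta(X)$ regular points meeting every bubble. A bubble containing a regular point contains a neighbourhood of it, so we may take $S$ disjoint from $P\cup Q$. The pair $(P\cup S,Q)$ satisfies (H). Theorem 2 forces $|P\cup S\cup Q|\ge RR(D)-\delta(X)$. ∎

*Proof of Corollary 3.* Only the case of a closed manifold remains. There every point is regular, and the only possible bubble is $X$. Take $P,Q$ as above. They satisfy (H) unless $P=Q\ne\emptyset$. In that case add one point to $P$, and use $|P\cup Q|+1\le|P|+|Q|$. ∎

A product $\Gamma_1\times\Gamma_2$ has no bubble. Indeed, a bubble would meet some general slice $\Gamma_1\times\{t\}$ in a nonempty graph without leaves. Such a graph contains a cycle that is nonzero in rational homology.

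*Proof of Corollary 4.* First, $h^0(2K)$ is finite. By Lemma 6.1, applied to $X$ or a truncation, all effective divisors equivalent to $2K$ are given on a small disc by tropical polynomials in one fixed set of $t$ monomials. Such a curve cannot contain $t$ points whose coordinates are linearly independent over $\mathbb Q$. Otherwise, join two monomials that tie at each point. The resulting graph has a cycle, which gives a nontrivial integer relation among the coordinates.

If $K+mD$ is equivalent to an effective divisor, then $h^0(K-mD)\le h^0(2K)$. Otherwise $h^0(K+mD)=0$. Apply Theorem 1 to $mD$ or to $-mD$ accordingly. ∎

## 7. Counterexamples: proof of Theorem 5

Both examples are suggested by the vanishing cycle of a node on a K3 surface. The proofs do not use this.

### 7.1. Eight triangles

Let $\Delta$ be the boundary of the tetrahedron $1234$, together with the triangles $125$, $156$, $567$ and $568$. Then $\chi(\Delta)=2$. For each edge $ij$, the table gives its diagonal entries in $M_i$ and $M_j$. They sum to $-\deg(ij)$, so they define a weak tropical complex.

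| edge | 12 | other edges of 1234 | 15 | 25 | 16 | 56 | 57, 58, 67, 68 |
|---|---|---|---|---|---|---|---|
| entries | −1, −2 | −1, −1 | −1, −1 | −1, 0 | −2, 1 | −2, −1 | −1, 0 |

All links are connected. Each $M_i$ comes from a configuration of curves on a rational surface:

* At 3 and 4, take three general lines in $\mathbb P^2$ and blow up two points on each.
* At 2, blow up one more point on one line, and include its exceptional curve.
* At 1, start as at 3, but take the two points on one line to be infinitely near along it. Include both of their exceptional curves.
* At 5, take the negative section and two fibres of $\mathbb F_1$. Blow up two points on one fibre, and include the exceptional curves.
* At 6, take two lines in $\mathbb P^2$. Blow up two points on one line, and include the exceptional curves.
* At 7 and 8, take two meeting rulings of $\mathbb P^1\times\mathbb P^1$.

Each configuration supports a class of positive square. So $\Delta$ is a tropical surface by the Hodge index theorem.

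Let $\psi$ be linear on triangles, with value 0 on the tetrahedron, 1 at vertices 5 and 6, and 2 at vertices 7 and 8. The table gives
$$\operatorname{div}\psi=[12]+[56]-[25]-[16]-[57]-[58]-[67]-[68]=K.$$
So $K\sim0$. By Lemma 2.3, $\delta(\Delta)=0$.

Put $D=[67]-[68]$. It is Cartier, with $f_6=\mathbf 1_{68}-\mathbf 1_{67}$, $f_7=\mathbf 1_{57}$ and $f_8=-\mathbf 1_{58}$. Hence $D^2=-2$ and $RR(D)=1$.

The automorphism $\tau$ exchanging 7 and 8 sends $D$ to $-D$. Suppose $\pm D$ is equivalent to an effective divisor $E$. Then $E+\tau E$ is effective and principal. The maximum principle of [C1, §2] says that a PL function with effective divisor is constant. So $E=0$, contradicting $D^2=-2$. Therefore
$$h^0(D)+h^0(K-D)=0<1=RR(D).$$

### 7.2. Smooth surfaces attaining the bound

**The surface.** Put $m=b+1$. Let $T$ be a tree with centre $o$ and $m$ arms. On arm $i$, mark points $n_i$ and $t_i$ at distances 1 and 2 from $o$. The arm stops at $t_i$, where we attach three infinite rays, called *ends*.

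Put $\rho(z)=\max\{0,\operatorname{dist}(o,z)-1\}$. Let $\ell:T\to\mathbb R$ equal 1 where $\rho=0$, with outward slope 3 on each $[n_i,t_i]$ and outward slope 1 on each end. Then $\ell$ is harmonic except at the $n_i$.

Let $\Pi\subset\mathbb R^3$ be the corner locus of $\max\{0,u_1,u_2,u_3\}$. Consider
$$\{(z,u)\in T\times\Pi:\ u_1+u_2+u_3=-\ell(z)\}.$$
Each fibre over $T$ is the boundary of a triangle with three legs attached. Form $X^\circ$ by filling in the triangle over each $n_i$.

Away from the $n_i$, the space $X^\circ$ is locally a product of smooth tropical curves. Near $n_i$, let $z$ be the outward coordinate centred at $n_i$, and use the coordinates $x_j=u_j+\rho$. There $X^\circ$ is the corner locus of
$$\max\{0,z,x_1,x_2,x_3\}\quad\text{in}\quad\{x_1+x_2+x_3=-1\}.$$
Its vertices are dual to unimodular simplices, so it is smooth.

Add a point at infinity to each leg. Over each end, $X^\circ$ is a piece of $\Pi$. Compactify that piece along its recession fan, which is unimodular with rays $-e_j$ and $(1,1,1)-3e_j$. The result is a compact tropical manifold $X$. It is homotopy equivalent to a circle with $m$ spanning discs, so $\chi(X)=m$.

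Let $F$ be the fibre over $o$. Then
$$K=(m-2)F+\operatorname{div}\big(\rho+\max\{0,u_1,u_2,u_3\}\big).\tag{7.1}$$
Indeed, the function has multiplicity 1 along the three curves traced by the triangle vertices, and along the boundaries of the filled triangles. It has multiplicity 2 along the fibres over the $t_i$, order $-1$ at infinity, and is linear elsewhere.

**The divisor.** Let $A,B,C$ be the ends at $t_1$. Choose a point $p$ over $t_1$, interior to the side $u_3=0$ of the triangle. Let $R_A^j$ be the ray from $p$ over $A$ in direction $-e_j$, and define $R_B^j$ likewise. Put
$$D=R_A^1-R_A^2-R_B^1+R_B^2.$$

Near $t_1$, let $w_A$ be the harmonic function that vanishes at $t_1$ and has slope $-1$ on $A$, slope 1 on $C$, and slope 0 on the other branches. Define $w_B$ likewise. Near $p$ we have $D=S_A-S_B$, where
$$S_A=\operatorname{div}\max\{0,\ u_1-u_1(p)-w_A\},$$
and similarly for $S_B$. So $D$ is Cartier.

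The displayed equation vanishes on $S_A$, and the same holds for $S_B$. So both local self-intersections are zero. The equation of $S_B$ restricts to $\max\{0,w_A-w_B\}$ on $S_A$, so $S_A\cdot S_B=1$. Hence $D^2=-2$. Since $D$ is disjoint from $F$, (7.1) gives $D\cdot K=0$. Thus $RR(D)=m-1=b$.

**Vanishing.** Restrict to a general fibre over $A$, which is a tropical curve of genus one. By (7.1), the classes of $D$ and $K-D$ restrict to $\pm([p_1]-[p_2])$, with $p_1,p_2$ distinct points of the cycle. Neither class is effective. An effective divisor restricts to an effective divisor on a general fibre, so $h^0(D)=h^0(K-D)=0$.

Finally, mark an interior point in each of $m-1$ filled triangles. A bubble avoiding these points omits those triangles. Removing facets with a free edge then eliminates, in order, the legs, the cylinders and the last triangle. So no such bubble exists, and $\beta(X)\le b$. Theorem 1 gives $\beta(X)\ge b$.

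For $b=1$, we have $K\sim0$ and $X$ is homotopy equivalent to $S^2$. So $X$ is a smooth tropical K3 surface. ∎
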